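\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\scrit}{s_{\mathrm c}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\cN}{\mathcal N}
\newcommand{\cB}{\mathcal B}
\newcommand{\PP}{\mathbb P}
\newcommand*{\lem}[1]{Lemma~\ref{#1}}
\newcommand*{\thm}[1]{Theorem~\ref{#1}}

\title{The critical speed for Poisson bullets is less than one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the bullet process, bullets leave the origin with independent speeds uniformly distributed
on $(0,1)$, and two bullets vanish when one catches the other. It has been conjectured that there
is a critical speed $\scrit$, strictly between $0$ and $1$, above which the first bullet can
survive forever and below which it cannot. Survival has been established when there are finitely
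many speeds, but for uniform speeds it was not known that the first bullet has any chance of
escaping. We prove the conjecture for bullets fired at the times of a Poisson process.
\end{abstract}

\section{Introduction}
In the bullet process, a gun fires bullets along the positive half-line, the first at time $0$ and
the rest at the times of a Poisson process. The speeds are independent and uniform on $(0,1)$. A
bullet keeps its speed until it catches or is caught by another, and then both disappear.

Exchanging time and space turns this into a one-sided form of ballistic annihilation, which
physicists introduced as a model of reaction kinetics \cite{EF85,BRL93,KRL95,Pia95}. The case of
three symmetric velocities is now well understood. Haslegrave \cite{Has18} showed that stationary
particles all perish when they are sufficiently rare, and Haslegrave, Sidoravicius and Tournier
\cite{HST21} located the threshold at $1/4$. These arguments use both the symmetry and the small
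number of velocities, and the bullet process has neither feature.

The bullet process is due to Wilson, and became known through a puzzle of Kleber and Wilson
\cite{KW14} in which the gun fires once per second. Broutin and Marckert \cite{BM20} found the law
of the number of survivors from finitely many shots. For speeds uniform on a finite set, Dygert,
Kinzel, Junge, Raymond, Slivken and Zhu \cite{DKJRSZ} proved that a first bullet with the second
largest speed can survive, with either constant or exponential delays. Sidoravicius and Tournier
\cite{ST17} obtained related results for symmetric ballistic annihilation.

Write $\sigma(s)$ for the probability that the first bullet survives forever if its speed is set to
$s$. It survives precisely when its path is not crossed in the process formed by the other bullets,
so $\sigma$ is nondecreasing. Let
\[\scrit:=\inf\{s\in(0,1]:\sigma(s)>0\}\,.\]
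The conjecture is that $0<\scrit<1$; it is stated for Poisson firing times in \cite{ST17}, and for
constant delays in \cite{DKJRSZ,Mei25}. Meisel \cite{Mei25} showed that $\scrit$ can be read off
from a single realisation, and his simulations with constant delays suggest a value near $0.75$.

The central question, known as the bullet problem, is whether $\scrit<1$, that is, whether the first
bullet survives with positive probability. We answer it for Poisson firing times, and obtain the
other half of the conjecture along the way. Our proof does not cover constant delays.

Two of our steps resemble those of \cite{Has18}. One is to cut the process when particles reach a barrier,
so that a fresh copy remains and the unknown quantity appears on both sides of an inequality
(\lem{restart}). The other is to control an awkward term by a measure-preserving rearrangement of a
block of colliding particles (\lem{rotate}). In \cite{Has18} the block is reversed; lacking
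symmetry, we rotate it, as in the cycle lemma. To make the cuts possible we embed the process in a
coalescing one using parity labels. This device is classical for random walks \cite{Arr81}, and
annihilation was related to coalescence for two velocities in \cite{BEK00}. Our rule makes the edge
of the system follow the chain of changes caused by adding one bullet, which is described in
\cite{BM20,Mei25}. The resulting Markov property is a relative of the one found by Piasecki
\cite{Pia95}.

\section{Results}
A bullet fired at time $x$ with speed $s$ reaches distance $t$ at time $x+t/s$, so we regard it as a
particle started at $x$ with velocity $1/s$. Subtracting $1$ from all velocities alters no
collision, and leaves positive velocities with distribution function $F(u)=u/(1+u)$. The first
bullet is now the leftmost particle, and fast bullets have velocities near $0$. Call this law
$\mu^+$, and write $\mu^-$ for its mirror image, for which $F(u)=1/(1-u)$ on $u<0$. Until
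\thm{slow}, $\mu$ is either law. We ignore null events such as triple collisions.

A \emph{letter} is a particle together with a velocity of law $\mu$, a parity which is equally
likely to be odd or even, and an exponential gap of mean $1$ on its left, all independent. A
\emph{word} $W$ is a nonempty finite sequence of letters, laid out from right to left with its first
particle at $0$. Its length $|W|$ is the sum of its gaps. The \emph{weight} $\nu$ of a set of words
is the sum over $j\geq1$ of the probability that $j$ independent letters form a word in the set.
Cutting, joining and permuting preserve weight. Also $\nu(|W|\in\mathrm d\ell)=\mathrm d\ell$, and
given $|W|=\ell$ the configuration $W^-$ obtained by deleting the first particle is a Poisson
process on $(-\ell,0)$.

When two particles meet they merge into a \emph{cluster}, whose parity is the sum of theirs. It takes
the velocity of the left-hand partner if that partner is odd, and of the right-hand partner
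otherwise. Clusters merge by the same rule. The \emph{right edge} $\rho_W(t)$ and the \emph{left
edge} are the paths of the rightmost and leftmost clusters. We use four consequences of the rule.
\begin{itemize}
\item[(F1)] The odd particles move and annihilate as if the even ones were absent. They therefore
give the bullet process; the rate of fire is immaterial.
\item[(F2)] Flipping the parity of the first particle changes no trajectory, and changes parities
only along the right edge. The same holds up to time $t$ for the first particle, and the right
edge, of any cluster present at time $t$.
\item[(F3)] The right edge is convex and the left edge is concave. Hence adjacent words do not
interact before time $t$ if and only if, when run separately, they are still in order at time $t$.
A word which ends as a single cluster of velocity $u$ stays in the strip $us-|W|\leq x\leq us$,
where $s$ denotes time.
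\item[(F4)] If all particles start on one side of a straight line, clusters which cross it never
return, and so have no further effect on that side.
\end{itemize}

The \emph{wall} $v$ is the line $x=vt$. Let $\cN_v(W)$ be the number of odd particles of $W^-$
which ever cross it. Fix $\theta\in(0,1/5]$ and put $q=(1+\theta)/2$. Let $b_v(\ell)$ be the mean of
$\theta^{\cN_v}$ given $|W|=\ell$; this is nondecreasing in $v$. Finally, let $\lambda(I,a)$ be the
weight of the words of length at most $a$ which end as a single cluster with velocity in $I$.

\begin{lemma}\label{criterion}
Suppose that $F(v)\int_0^\infty b_v\leq1/2$, and lay out independent letters to the right of $0$.
With probability at least $1/2$, for every $j$ the nearest $j$ letters produce no crossing of the
line $x=vt$.
\end{lemma}
\begin{proof}
The first cluster to cross consists of the nearest $i$ letters for some $i$, and has velocity less
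than $v$. So a crossing has probability at most $\lambda((-\infty,v),\infty)$. A word counted here
stays to the left of the wall $v$ by (F3). Its first particle is therefore slower than $v$, and
$\cN_v=0$ by (F1) and (F2). Such words have weight at most $F(v)\int_0^\infty b_v$.
\end{proof}

To estimate $b_v$, we record the clusters of $W^-$ as they reach the wall. A \emph{jump} from $y$ is
a word $C$ which, when started at $-y$, is a single cluster at the time $t$ when it reaches the
wall. Its \emph{take-off} and \emph{landing levels} are
\[u=v+y/t\,,\qquad u'=v+(y+|C|)/t\,,\]
and its \emph{progress} is $\log(1+|C|/y)=\log\frac{u'-v}{u-v}$. A \emph{history} consists of a gap
$y_0$ and jumps $C_1,\dots,C_k$, where $k\geq0$, such that $C_i$ is a jump from $y_{i-1}$ at time
$t_i$, $y_i=y_{i-1}+|C_i|$ and $0=t_0<t_1<\dots<t_k$. We write $Y_t$ for the current value of $y_i$,
and call $v+Y_t/t$ the \emph{level} at time $t$. By (F3) and (F4), at any time $W^-$ splits uniquely
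into a history and, if any letters remain, a word which has not yet reached the wall; every such
pair arises.

The \emph{$q$-weight} of a set of histories is $\int q^k\dd\nu$. By (F2), averaging
$\theta^{\cN_v}$ over the parities of the $k$ clusters gives $q^k$. In particular, the histories
with $y_k\in A$ have $q$-weight at most $\int_Ab_v$. A history is \emph{$(T,\delta)$-active} if
$y_{i-1}\geq\delta t_i$ whenever $t_i\geq T$. It remains active if $T$ is increased or $\delta$ is
decreased.

\begin{lemma}\label{restart}
Let $g(\ell)=(1+\ell/a)^r$ with $a,r>0$, and write $B_v=B_v(g,N)=\int_0^Ng\,b_v$. For $T\geq0$ and
$\delta>0$,
\[B_v\leq\int g(y_k)\bigl(1+\theta^{-1}F(u)B_u\bigr)q^k\dd\nu\,,\qquad u=v+\min(\delta,y_k/T)\,,\]
where the integral is over $(T,\delta)$-active histories with $y_k\leq N$.
\end{lemma}
\begin{proof}
Stop at the first time $\tau\geq T$ with $Y_\tau\leq\delta\tau$. The history so far is active, and
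the level $u^*$ at time $\tau$ is at most $u$. If no letters remain we obtain the term $1$.
Otherwise they form a word $W'$, whose right edge stays until time $\tau$ to the left of the line of
velocity $u^*$ through its first particle. That particle is thus slower than $u$.

An odd particle of $W'^-$ can cross this line only after time $\tau$, when the line lies beyond the
wall, so it must also cross the wall. By (F2) and (F4), deleting the first particle changes the
number of odd crossings of the wall by at most one. Hence $W'$ produces at least $\cN_u(W')-1$ odd
crossings. Since $\cN_u(W')$ does not depend on the first velocity and $g$ is submultiplicative, the
result follows.
\end{proof}

Our tool for bounding active histories is the following function. Given $n\geq1$, let
\[\Omega(u,t)=\int e^{-|W|/n}\,\mathbf 1\{\rho_W(t)\leq ut\}\dd\nu\,,\qquad G(u,t)=\Omega(u,t)/F(u)\,.\]
When $\mu=\mu^+$, let $Z(u,t)$ be the weight of the words with $|W|+\rho_W(t)\leq ut$. These are the
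words which, if placed with their left end at $0$, have entirely crossed the line $x=us$ by time
$t$. This set increases with $u$ and, by (F4), with $t$. Its members have length at most $ut$.

\begin{lemma}\label{omega}
\begin{itemize}
\item[(a)] We have $F(u)/2\leq\Omega(u,t)\leq n$. Moreover $\Omega$ is nonincreasing in $t$, and $G$
is nondecreasing in $u$.
\item[(b)] If $a\leq n$ and $I\subset(u+a/t,u']$, then $\Omega(u',t)\geq e^{-1}\lambda(I,a)\,\Omega(u,t)$.
\item[(c)] If $\mu=\mu^+$, $\alpha\leq1$, $Z(u,t)\geq\alpha$ and $u\leq u'\leq4n/t$, then
\[G(u',t)\geq\bigl(1-F(u)/F(u')\bigr)(1+\alpha/250)\,G(u,t)\,.\]
\end{itemize}
\end{lemma}
\begin{proof}
The upper bound in (a) is trivial, the lower bound comes from one-letter words, and monotonicity in
$t$ follows from convexity. Let $S(u)$ be the integral of $e^{-|W|/n}$ over the words for which no
odd particle of $W^-$ crosses the wall $u$ by time $t$. It is nondecreasing in $u$. If
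$\rho_W(t)\leq ut$ then the first velocity is at most $u$, and $W$ is counted by $S(u)$, by
(F1)--(F3). Thus
\begin{equation}\Omega(u,t)\leq F(u)S(u)\,.\label{FS}\end{equation}
Conversely, if $W$ is counted by $S(u'')$ and has first velocity $u''$, then its first particle meets
only even clusters, and $\rho_W(t)=u''t$. Hence $\Omega(u',t)\geq\Omega(u,t)+(F(u')-F(u))S(u)$ for
$u'\geq u$, and \eqref{FS} completes (a).

For (b), attach a word counted by $\lambda(I,a)$ to the right of a word counted by $\Omega(u,t)$. At
time $t$ the former lies in $(ut,u't]$ and the latter lies to the left of $ut$. So they have not
interacted, the cut can be recovered, and the result is counted by $\Omega(u',t)$.

For (c), let $u''\in[u,u']$, and let $Z_1$ be the weight of the words counted by $Z=Z(u'',t)$ which
cross as a single cluster. Splitting off the first cluster to cross gives $Z\leq Z_1(1+Z)$, so
$Z_1\geq\alpha/2$. Take a word counted by $S(u'')$ with first velocity $u''$. If its first particle
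is odd, we may also attach on its right any word counted by $Z_1$. This has length at most $4n$, and
is absorbed without a change of velocity. All the resulting words are counted by $\Omega(u',t)$.
They are distinct, since the velocity of the right edge at time $t$ identifies the original first
particle. Therefore $\Omega(u',t)\geq(F(u')-F(u))S(u)(1+e^{-4}\alpha/4)$, and we apply \eqref{FS}.
\end{proof}

The next lemma says that a jump over an interval of levels can be rearranged into a cluster whose
velocity lies in that interval.

\begin{lemma}\label{rotate}
Fix $y>0$, $a<a'$ and an interval $I$ with $\mu(I)>0$. The jumps $C$ from $y$ with $I\subset[u,u']$
and $a<|C|\leq a'$ have weight at most
\[\frac{4F(\inf I)}{\mu(I)}\bigl(\lambda(I,a')-\lambda(I,a)\bigr)\,.\]
\end{lemma}
\begin{proof}
Fix $u''\in I$. Call a word $W$ \emph{closed} if all odd particles of $W^-$ are annihilated inside
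the strip $u''s-|W|\leq x\leq u''s$. Let $\chi(u'')$ be the weight of the closed words with length in
$(a,a']$.

Let $C$ be one of our jumps, made at time $t$. Its first velocity is at most $\inf I$. By (F3) its
trajectories up to time $t$ lie in the triangle whose base is the interval occupied by $C$ and whose
apex is the point where it meets the wall. This triangle lies in the strip. By (F1) and (F2), the
odd particles of $C^-$ stay in the triangle until time $t$, and at most one is then left. If none is
left, $C$ is closed.

If one is left, it is at the apex and has absorbed everything to its left. So $t$ is the time at
which the left edge of $C^-$ first meets the wall. Flip the first particle of the leftmost cluster
of $C^-$ at that time. By (F2) this operation is a weight-preserving involution. It changes parities
only along the right edge of that cluster, which lies in the triangle, and it leaves every cluster
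even at time $t$. The result is closed. Since closedness does not involve the first particle, our
jumps have weight at most $2F(\inf I)\chi(u'')$.

Now take a closed word whose first letter $\bullet$ is odd and has velocity $u''$. Write it from
right to left as $\bullet A A'$, where $A$ consists of the letters in those final clusters of $W^-$
which are faster than $u''$. The blocks $A$ and $A'$ do not interact in $W^-$, and either may be
empty. Rotate the word to $A'\bullet A$. Both blocks eventually cross the line of $\bullet$
entirely, and closedness says that they do so in even clusters. So the new word ends as a single
cluster of velocity $u''$. This velocity identifies $\bullet$, so the rotation is injective, and
$\frac12\int_I\chi\dd\mu\leq\lambda(I,a')-\lambda(I,a)$. Averaging our first bound over $u''\in I$
completes the proof.
\end{proof}

For the next two lemmas, fix $p>0$, let $n$ be large and put $L=\log n$. Assume that $T\geq1$ and
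$F(v),\delta\geq n^{-20}$, and consider only $(T,\delta)$-active histories with $y_k\leq2n$. A set of
these is \emph{negligible} if its $q$-weight is $O(n^{-p-1})$, uniformly in $v,\delta,T$ and $\theta$.
Their total weight is at most $2n$ and $q\leq0.6$, so those with $k>k_pL$ are negligible, where
$k_p=2(p+2)$. We always discard them.

A jump is \emph{late} if its time is at least $T$. Late jumps occur before time $2n/\delta$, and so
in at most $32L$ \emph{windows} $[2^j,2^{j+1})$. Write $\omega(y,t)=\Omega(v+y/t,t)$; this is
continuous and nonincreasing in $t$, with $\omega(y,0)=n$. The \emph{rise} of a jump is
\[J=\log\bigl(\Omega(u',t)/\Omega(u,t)\bigr)\geq0\,.\]
Along a history, let $H$ be the measure on $(0,t_k]$ given by
$\mathrm dH=-\mathrm d_t\log\omega(y_{i-1},t)$ on $(t_{i-1},t_i]$. A family of late jumps is
\emph{$\beta$-rare} if, for each $y$ and each window, those of its jumps from $y$ in that window
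which have $J<\log(1/\beta)$ have total weight at most $\beta$.

\begin{lemma}\label{chain}
\begin{itemize}
\item[(a)] Let $\cB$ be a measurable set of pairs $(y,t)$. Let $k^*$ be the number of jumps made
from $\cB$, and $H^*$ the $H$-measure of the times with $(Y_t,t)\in\cB$. For each fixed $k$,
\[\int\exp\Bigl((1-q)\sum_iJ_i+H^*/4-k^*\Bigr)q^k\dd\nu\leq e^2\bigl(2n/F(v)\bigr)^q\,.\]
\item[(b)] There is $C_p$ such that, if $\zeta>0$ and $\beta=e^{-C_p/\zeta}$, the histories using at
least $\zeta L$ jumps from a given $\beta$-rare family are negligible.
\end{itemize}
\end{lemma}
\begin{proof}
Choose an exponential gap $y_0$, and start at $-y_0$ an independent word of law
$e^{-|W|/n}\nu/n$. Let $\PP(\mathrm dh)$ be the probability that the first $k$ jumps form the history
$h$ and some letters remain. With $D=\log(n/\omega(y_k,t_k))$, we have
\begin{equation}\PP(\mathrm dh)=e^{-(y_k-y_0)/n}e^{-D}\nu(\mathrm dh)\,,\qquad\text{so}\qquad
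\nu\leq e^{2+D}\,\PP\,.\label{density}\end{equation}
By \lem{omega}(a), $e^D\leq2n/F(v)$. Telescoping shows that $H$ has total mass $D+\sum_iJ_i$.

Given the first $i-1$ jumps, there is no further jump by time $t$ with probability
$\omega(y_{i-1},t)/\omega(y_{i-1},t_{i-1})$. So the next jump occurs at rate $\mathrm dH$. Let $r=1/4$
on $\cB$ and $r=q$ elsewhere. The conditional expectation of
$r(y_{i-1},t_i)\exp\int_{t_{i-1}}^{t_i}(1-r)\dd H$ is at most $\int re^{-\int r\,\mathrm dH}\dd H\leq1$.
Multiplying over $i$, and using $4q<e$ and $q-1/4\geq1/4$, gives
\[\int q^ke^{-k^*}\exp\Bigl((1-q)\Bigl(D+\sum_iJ_i\Bigr)+H^*/4\Bigr)\dd\PP\leq1\,.\]
Now (a) follows from \eqref{density}.

For (b), fix $k\leq k_pL$. By (a) with $\cB$ empty, the histories having $\zeta L/2$ or more jumps
with $J\geq\frac12\log(1/\beta)$ have $q$-weight at most $n^{22}\beta^{\zeta L/10}$. Any other history
in question uses at least $\zeta L/2$ jumps of the family with $J<\frac12\log(1/\beta)$. Reveal the
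process one step at a time, ending a step at each late jump and at the end of each window. There are
at most $(k_p+32)L$ steps. In each step, such a jump has conditional probability at most
$\beta\cdot\beta^{-1/2}$, because its probability is at most $e^J$ times its weight. By
\eqref{density}, these histories have weight at most $n^{22}2^{(k_p+32)L}\beta^{\zeta L/4}$. Sum over
$k$, and take $C_p$ large.
\end{proof}

Given $\eta\leq1/2$ and $P\geq1$, call a jump \emph{short} if its progress is at most $\eta$,
\emph{long} if it exceeds $P$, and \emph{moderate} otherwise. Divide the levels into the intervals
$v+[e^{j\eta/4},e^{(j+1)\eta/4})$. Attach each moderate jump to the second interval $I$ lying wholly
above its take-off level $u$, so that
\begin{equation}e^{\eta/4}(u-v)<\inf I-v<\sup I-v\leq e^{3\eta/4}(u-v)\,.\label{attach}\end{equation}

\begin{lemma}\label{moderate}
Take $R$ of these intervals, each satisfying $F(\inf I)\leq\Gamma\mu(I)$, and let $\zeta>0$. Outside a
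negligible set, a history has at most $\zeta L+K'R$ late moderate jumps attached to them. Here $K'$ is
bounded by a polynomial in $\Gamma$, $P$, $1/\eta$ and $e^{1/\zeta}$ which depends only on $p$.
\end{lemma}
\begin{proof}
Let $\beta=e^{-C_p/\zeta}$, $\beta'=\eta\beta/(20\Gamma)$, $j_0=\lceil\log_2(8e^P/\eta)\rceil$ and
$a_j(I)=\lambda(I,\eta2^{j-2})$. Call $(I,j)$ \emph{bad} if $a_j(I)\leq e/\beta$ and
$a_{j+j_0}(I)-a_j(I)>\beta'$. Since $a_j(I)$ increases with $j$, each $I$ lies in at most
$j_0(1+e/(\beta\beta'))$ bad pairs. A history has at most $1+1/\eta$ moderate jumps from points
$y\in[2^j,2^{j+1})$. So at most $K'R$ of the jumps in question belong to bad pairs.

The remaining jumps form a $\beta$-rare family. Indeed, if $a_j(I)>e/\beta$ then $J>\log(1/\beta)$, by
\eqref{attach} and \lem{omega}(b). Otherwise \lem{rotate} shows that the moderate jumps from $y$
attached to $I$ have weight at most $4\Gamma\beta'$. For a given $y$, at most $5/\eta$ intervals occur
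in one window. Now apply \lem{chain}(b).
\end{proof}

We next show that two estimates on active histories are enough. Write $V(v)=1/v$ for $v>0$ if
$\mu=\mu^+$, and $V(v)=|v|$ for $v<0$ if $\mu=\mu^-$. In both cases
$1/(2V(v))\leq F(v)\leq1/V(v)$ when $V(v)\geq1$. Given $\kappa\in(0,10^{-3}]$, the estimates are as
follows.
\begin{itemize}
\item[(A)] There are $M>1$ and $K_1$ with the following property. For every $K_2$, if $V=V(v)$ is
large enough and $V(v+\delta)=V/M$, then for some $T$
\[\int\bigl(1+y_k/V^{K_1}\bigr)^{\kappa/16}q^k\dd\nu\leq V^{0.7}\,,\]
where the integral is over $(T,\delta)$-active histories with $y_k\leq V^{K_2}$.
\item[(D$_p$)] There is $K\geq1$ with the following property. If $V(v)\geq4$, $0<\gamma\leq1$ and
$\log n\geq K\gamma^{-K}\log V(v)$, then the $(n^\kappa,\gamma|v|)$-active histories with
$n\leq y_k\leq2n$ have $q$-weight at most $n^{-p}$.
\end{itemize}

\begin{lemma}\label{closure}
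If (A) and (D$_\kappa$) hold, then $F(v)\int_0^\infty b_v\leq1/2$ for some $v$ with $V(v)\geq4$. If
(D$_p$) holds for every $p$, we may also arrange that $\int_N^\infty b_v=O(N^{-p})$ for every $p$.
\end{lemma}
\begin{proof}
Take $K_2$ to be a large integer, and then $V$ large. Let $V(v_0)=V$, $N_0=V^{K_2}$ and
$g(\ell)=(1+\ell/V^{K_1})^{\kappa/16}$. Consider the walls with parameters
$V,V/M,\dots,V/M^{8K_2}$. If $v,v'$ are consecutive among these, then \lem{restart} and (A), used with
$2K_2$, give $B_v(g,N_0)\leq V^{0.7}+V^{-1/4}B_{v'}(g,N_0)$. Since $B_{v'}(g,N_0)\leq N_0^2$ always
holds, we obtain
\begin{equation}B_{v_0}(g,N_0)\leq V^{3/4}\,.\label{base}\end{equation}

We now pass to larger scales, at the price of lowering the wall slightly. Suppose that (D$_p$) holds,
where $p\geq\kappa$, and put $c=\kappa^2/200$ and $m=\lceil2(p+2)/c\rceil$. Let
$v\in[v_0-|v_0|/2,v_0]$, $\gamma\leq1/(8m)$ and $N\geq N_0$, with $N$ also large in terms of $p$, and
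suppose that
\begin{equation}B_v(g,N^{1/4})\leq2V^{3/4}\,,\qquad\log N\geq4K(\gamma/2)^{-K}\log4V\,.\label{hyp}\end{equation}
Put $\delta=\gamma|v_0|$ and $\tilde g(\ell)=(1+\ell/N^{1/4})^{p/2}$, and write
$\tilde B_u=B_u(\tilde g,N)$. We claim that
\begin{equation}\tilde B_{v-2m\delta}\leq15V^{3/4}\,.\label{step}\end{equation}
Apply \lem{restart} with $T=N^{\kappa/4}$ to a wall $u\in[v-2m\delta,v-\delta]$, noting that
$V\leq V(u)\leq4V$ and $\delta\geq\gamma|u|/2$. We bound $\int\tilde g(y_k)q^k\dd\nu$ in three ranges.
By \eqref{hyp}, the histories with $y_k\leq T^{1/2}$ contribute at most $4V^{3/4}$, and those with
$T^{1/2}<y_k\leq N^{1/4}$ contribute at most $2^{1+p/2}V^{3/4}(V^{K_1}/T^{1/2})^{\kappa/16}$. By
(D$_p$), summed over dyadic scales, those with $y_k>N^{1/4}$ contribute $O(N^{-p/4})$. As $K_2$ is
large, the last two contributions total at most $N^{-c}$. Therefore
\[\tilde B_u\leq5V^{3/4}+\tfrac14\tilde B_{u+T^{-1/2}}+N^{-c}\tilde B_{u+\delta}\,.\]
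We always have $\tilde B_u\leq N^{p+2}$. Iterate on the middle term $\lceil(p+2)\log N\rceil$ times.
This moves the wall by less than $\delta$, since $\delta\geq1/(V\log N)$ by \eqref{hyp}. We obtain
$\tilde B_u\leq7V^{3/4}+N^{-c/2}\tilde B_{u+2\delta}$ for $u\leq v-2\delta$, and $m$ iterations of this
give \eqref{step}.

Take $p=\kappa$, and for $j\geq1$ let $N_j=N_{j-1}^2$, $\gamma_j=1/(8mj^2)$ and
$v_j=v_{j-1}-2m\gamma_j|v_0|$. Then $v_j\geq v_0-|v_0|/2$, and the second part of \eqref{hyp} holds for
every pair $(N_j,\gamma_j)$ because $K_2$ is large. We show by induction from \eqref{base} that
$B_{v_j}(g,N_j)\leq(2-2^{-j})V^{3/4}$. On $[N_{j-1},N_j]$ we have $g\leq2N_j^{-\kappa/16}\tilde g$, so by
\eqref{step} this range contributes at most $30V^{3/4}N_j^{-\kappa/16}\leq2^{-j}V^{3/4}$. This
completes the induction. Thus $v=v_0-|v_0|/2$ satisfies $\int_0^\infty g\,b_v\leq2V^{3/4}$, and
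$F(v)\leq1/V$ gives the first statement.

For the second, apply \eqref{step} at this $v$ with any $p$, with $\gamma=1/(8m)$ and with $N$ large.
It gives $\int_{N/2}^Nb_{v-|v_0|/4}=O(N^{-3p/8})$, and the wall $v-|v_0|/4$ does not depend on $p$.
\end{proof}

We first apply this to $\mu^-$, which deals with slow bullets. Let $a_w(\ell)$ be the probability that,
for a Poisson configuration on $(0,\ell)$ with law $\mu^+$, no odd particle crosses the line $x=wt$.

\begin{theorem}\label{slow}
There is $w\geq4$ such that $\int_N^\infty a_w=O(N^{-p})$ for every $p$. Moreover
$\scrit\geq1/(1+w)$.
\end{theorem}
\begin{proof}
Let $\mu=\mu^-$, $\theta=1/5$ and $\kappa=10^{-3}$, and write $V=|v|$. The words of length at most $N$
with a gap exceeding $\ell_0$ have weight at most $(1+N)^2e^{-\ell_0}$. For any other word, since all
particles move to the left,
\begin{equation}y_0\leq\ell_0\,,\qquad y_i\leq Vt_i+\ell_0\,.\label{left}\end{equation}

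For (A), take $M=10$, $K_1=1$, $T=0$, $N=V^{K_2}$ and $\ell_0=\log^2N$. Activity and \eqref{left} give
$y_i\leq\frac{10}9y_{i-1}+\ell_0$, so $y_k\leq10(10/9)^k\ell_0$. The integral in (A) is therefore
$O\bigl(\ell_0^2\sum_k0.6^k(10/9)^{2k}\bigr)=O(\ell_0^2)$, as required.

For (D$_p$), take $\ell_0=L^2$, $\eta=1/(4k_p)$ and $P=1+\log(2/\gamma)$, and let $K$ be large. By
\eqref{left}, the late jumps have total progress at least $L/2$, and none is long. The short ones
account for at most $L/4$, so at least $L/(4P)$ are moderate. Their landing levels are at most
$L^2/T$, so by \eqref{attach} they are attached to intervals inside $(v+\delta,0)$. There are
$O(P/\eta)$ such intervals, and we may take $\Gamma=O(1/(\eta\gamma))$. With $\zeta=1/(8P)$, the term
$K'R$ in \lem{moderate} is bounded by a polynomial in $1/\gamma$, and so is less than $L/(8P)$. Hence
all these histories are negligible.

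\lem{closure} now provides a wall $-w$. By reflection and (F1), $a_w\leq b_{-w}$, which proves the
first statement.

Suppose that $\sigma(1/(1+w'))>0$ for some $w'>w$. Given that a bullet has velocity in $[w,w']$, the
later bullets fail to cross its path with probability at least $\sigma(1/(1+w'))$. Independently, by
the reflection of \lem{criterion}, the earlier ones fail to do so with probability at least $1/2$. So
the expected number of survivors among the first $i$ bullets grows linearly in $i$. But survivors have
decreasing speeds, and the longest decreasing subsequence of $i$ independent speeds has expected
length $O(\sqrt i)$. This is a contradiction.
\end{proof}

From now on $\mu=\mu^+$, $0<v\leq1/4$, and $w$ is as in \thm{slow}; constants may depend on $w$. We use
Lemmas \ref{chain} and \ref{moderate} with $p=1$, and with $T$ at least a fixed power of $n$.

We may then discard the histories with a jump landing above level $w$ at some $y_i\geq T$. Indeed, take
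the first such jump, and make $C_1,\dots,C_i$ even. By (F3), the resulting configuration on $(-y_i,0)$
has no odd crossing of the line of velocity $w$ from its left end. So these initial segments have
$q$-weight at most $2^{k_1L}\int_T^\infty a_w$, and their continuations have weight at most $1+2n$. The
product is negligible by \thm{slow}. The histories with $y_0>T$ are also negligible.

In the remaining histories, every late jump has both levels in $[v+\delta,w]$, and $Y_t\leq wT$ for
$t<T$. If $y_k\geq n$, the total progress $\Pi$ of the late jumps therefore satisfies
\begin{equation}L-\log(wT)\leq\Pi\leq\log(2n/\delta)\,.\label{progress}\end{equation}
By \lem{omega}(a), a jump of progress $\pi$ has $J\geq\log(F(u')/F(u))=\pi-\xi$, where its \emph{loss} is
\begin{equation}\xi=\int_{z=u}^{u'}\Bigl(\frac vz+\frac{z-v}{1+z}\Bigr)\dd\log(z-v)\leq\pi\,.\label{loss}\end{equation}
This is where we use that $F$ is nearly linear at $0$. If there were no losses, the rises would almost
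exactly cancel the factor $n^q$ in \lem{chain}(a). To prove (D$_\kappa$) we need a further gain.

\begin{lemma}\label{decay}
There is $\kappa\in(0,10^{-3}]$ such that (D$_\kappa$) holds for $\mu^+$, with the same $K$ for all
$\theta\leq\kappa$.
\end{lemma}
\begin{proof}
Let $\alpha$ be the value of $\beta$ in \lem{chain}(b) for $\zeta=1/200$. Put
$c=\alpha/(1000\log(2000/\alpha))$ and $\kappa=\min(10^{-3},c/40)$. We have $T=n^\kappa$ and
$\delta=\gamma v$. For large $K$, \eqref{progress} gives $(1-2\kappa)L\leq\Pi\leq2L$, and also
$2/F(v)\leq n^\kappa$.

Let $Q=\log(4w/\gamma)$, $\eta=\kappa/k_1$, $P=2Q/\kappa$ and $\zeta=\kappa/(2P)$. Apply \lem{moderate} to
the intervals inside $[v+\delta,w]$, for which $R=O(\log(w/\delta))$ and $\Gamma=O(1/\gamma)$. Here $K'$
is bounded by a polynomial in $1/\gamma$. So for large $K$ we may assume that there are at most
$\kappa L/P$ late moderate jumps. The short and the moderate late jumps then each have total progress
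at most $\kappa L$. There are at most $\kappa L/Q$ long late jumps. Each has loss at most $Q$, and makes
progress at most $Q$ outside the range of levels $[2v,1]$. In particular,
\begin{equation}\sum_iJ_i\geq(1-5\kappa)L\,.\label{baseline}\end{equation}

Call a level $u\in[2v,1]$ \emph{bare} at time $t$ if $Z(4u,t)\leq\alpha$. It is then bare at all earlier
times. Let $\cB$ be the set of $(y,t)$ such that $t\geq T$ and $v+y/t$ is bare at time $t$. The short
jumps from $\cB$ form an $\alpha$-rare family. Indeed, such a jump $C$ has $|C|+\rho_C(t)\leq2ut$. If
$(y,t^*)\in\cB$ is in the same window, with $t^*\geq t$ and level $u^*$, then $u\leq2u^*$, so $C$ is
counted by $Z(4u^*,t^*)\leq\alpha$. By \lem{chain}(b) we may therefore assume that
$k^*\leq(1/200+2\kappa)L$. Let
\[E=\int_T^{t_k}\mathbf 1\{(Y_t,t)\in\cB\}\,\frac{\mathrm dt}t\,.\]

Suppose first that $E\geq L/4$. By \lem{omega}(a), between jumps at level $u\in[2v,1]$ we have
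\[\mathrm dH\geq-\mathrm d\log F(u)=\frac{u-v}{u(1+u)}\,\frac{\mathrm dt}t\geq\frac{\mathrm dt}{4t}\,.\]
Thus $H^*\geq L/16$, and $H^*/4-k^*\geq7\kappa L$.

Now suppose that $E<L/4$. Between two late jumps over a given level, the history descends through that
level; and if the level is bare at the second jump, it was bare during the descent. During a descent
$\log(u-v)$ decreases at unit rate in $\log t$. Integrating over levels, the late jumps make progress
at most $E+\log(1/v)$ across levels which are bare at the time. Hence the long late jumps make
progress at least $L/2$ across levels in $[2v,1]$ which are not bare.

For a single jump at time $t$, these levels form an interval, with endpoints $z\leq z'$ say. Its
contribution to the progress is some $x\leq\log(2z'/z)$, and $z't\leq2y_i\leq4n$. Above $4z$,
\lem{omega}(c) shows that $\log G(\cdot,t)$ increases by at least $\alpha/1000$ whenever the level is
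multiplied by $2000/\alpha$, as long as it stays below $z'$. So this jump has
$J\geq\log(F(u')/F(u))+cx-1$. Consequently the right-hand side of \eqref{baseline} may be increased by
$(c/2-\kappa)L$, and $(1-q)(c/2-\kappa)\geq7\kappa$.

Apply \lem{chain}(a), with the set $\cB$ in the first case and the empty set in the second, and sum over
$k$. The histories we have retained have $q$-weight $O(Ln^b)$, where
\[b=q(1+\kappa)-(1-q)(1-5\kappa)-7\kappa\leq\theta-4\kappa\leq-3\kappa\,.\]
Together with the negligible sets, this is at most $n^{-\kappa}$ for large $K$.
\end{proof}

\lem{decay} says nothing about lengths below $V^K$. There we have no gain, but we can make the losses as
small as we please.

\begin{lemma}\label{start}
With $\kappa$ as in \lem{decay}, (A) holds for $\mu^+$ if $\theta$ is small enough.
\end{lemma}
\begin{proof}
Let $K\geq1/\kappa$ be as in \lem{decay}, and put $\varepsilon=1/(2000K)$. Take
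$\theta=\varepsilon$, $M=1/\varepsilon$, $K_1=K$ and $T=V^{0.01}$, where $V=1/v$. By \lem{decay} with
$\gamma=1$, the histories with $y_k\geq V^K$ contribute $O(1)$ to the integral in (A). Those with
$y_k\leq V^{0.1}$ contribute at most $2V^{0.1}$. It therefore suffices to show that, for
$V^{0.1}\leq n\leq V^K$, those with $n\leq y_k\leq2n$ have $q$-weight at most $V^{0.65}$.

By \eqref{progress}, $\Pi\leq22L$. Late jumps take off from levels at least $v/\varepsilon$, so the first
term in \eqref{loss} contributes at most $\varepsilon\Pi$ in total. The same bound holds for the second
term, summed over the jumps landing at or below level $\varepsilon$.

For any other late jump, the second term contributes at most $\min(\pi,\log(1+w))$. Take
$\eta=\varepsilon/k_1$, $P=\log(1+w)/\varepsilon$ and $\zeta=1/P$. The short jumps then contribute at most
$\varepsilon L$, and the long ones at most $22\varepsilon L$. A moderate jump landing above $\varepsilon$
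has $u-v\geq e^{-P}\varepsilon/2$. So \lem{moderate} applies with $R$ and $\Gamma$ bounded independently of
$V$, and outside a negligible set the moderate jumps contribute at most $2\varepsilon L$.

Hence $\sum_iJ_i\geq L-\log(wT)-70\varepsilon L$. By \lem{chain}(a) with $\cB$ empty, the $q$-weight is
$O(LV^{0.6}T^{1/2}n^{36\varepsilon})$, which is at most $V^{0.65}$ for large $V$.
\end{proof}

\begin{theorem}\label{main}
There is $s<1$ with $\sigma(s)\geq1/2$. Consequently $0<\scrit<1$, and the first bullet survives forever
with positive probability.
\end{theorem}
\begin{proof}
Lemmas \ref{closure}, \ref{decay} and \ref{start} give $v>0$ with $F(v)\int_0^\infty b_v\leq1/2$. Give the
first bullet speed $s=1/(1+v)$, so that its path is the line $x=vt$. All velocities are positive, so
whether this line is crossed by time $t$ depends only on the finitely many letters in $(0,vt)$. By
\lem{criterion} and (F1), with probability at least $1/2$ it is never crossed. Thus $\sigma(s)\geq1/2$,
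and $\scrit>0$ by \thm{slow}.
\end{proof}

The constants in the proof are far too poor to give a useful numerical bound on $\scrit$. The Poisson
assumption enters through the parity labels: we need the firing times to arise by keeping each point of a
renewal process with probability $1/2$, so that each cluster reaching the wall is equally likely to be odd
or even. Constant delays have no such representation, and in that case the problem remains open.

\end{document}
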